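# Lattices Meeting the Minkowski–Hlawka Bound in Subexponential Time From Randomness Condensers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Random linear codes meet the Gilbert–Varshamov bound, and random lattices meet its Euclidean counterpart, the Minkowski–Hlawka bound. The ensembles known to do so unconditionally have at least exponential size, and finding a good member takes at least exponential time. We remove both obstacles in the Euclidean case. For every $\epsilon>0$ there is $c>0$ such that a lattice packing of $\mathbb R^n$ with density at least $2^{-(1+\epsilon)n}$ can be constructed deterministically in time $2^{O(n^{1-c})}$, or sampled in polynomial time from $O(n^{1-c})$ random bits. Density $2^{-n-o(n)}$ is reached in time $2^{o(n)}$. The lattices can be list decoded up to their designed distance within the same time, and they achieve the capacity of the unconstrained Gaussian channel. The method also meets the Gilbert–Varshamov bound for additive weights on $\mathbb Z^n$, such as the $\ell_1$ weight. The main tool is an explicit linear condenser with a worst-case guarantee for memoryless noise.

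## I. Introduction

Many basic existence results in coding theory are proved by averaging. One chooses a linear map at random, shows that its kernel is unlikely to contain a short nonzero vector, and concludes that a good code exists. In the Hamming metric this gives the Gilbert–Varshamov (GV) bound. In the Euclidean metric it gives the theorem of Minkowski and Hlawka [1], that some lattice packs $\mathbb R^n$ with density at least $2^{-n}$. The latter bound has been improved only by subexponential factors, recently by a factor of order $n^2$ [2]. Neither argument identifies a good object, and it is a long-standing problem to find one, or even a small ensemble that contains one.

For random noise, small ensembles are available. Cheraghchi [3] showed that a linear lossless condenser supplies the parity checks of a capacity achieving ensemble for arbitrary additive noise, and obtained ensembles of polynomial size. He noted two drawbacks: one cannot tell which members are good, and the general decoder is an exhaustive search. Moreover, these ensembles are only guaranteed to correct most noise vectors. The classical ensembles that they replace have exponential size, but they also meet the GV bound.

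This worst-case guarantee has been hard to keep in a small ensemble. Small ensembles on the GV bound exist under hardness assumptions [4], but an unconditional one using $o(n)$ random bits is an open problem [5]. The obstacle is that a union bound over exponentially many short vectors needs events of exponentially small probability, and hence a linear number of random bits.

For lattices the situation has been similar. The Minkowski–Hlawka argument can be made effective by lifting codes to $\mathbb Z^n$ [6]–[8], at a cost that is at least exponential. Algebraic constructions lose a constant in the exponent. The polynomial-time lattices of Litsyn and Tsfasman [9] have density about $2^{-2.30n}$, their nonlattice packings about $2^{-1.31n}$, and the lattices of Rosenbloom and Tsfasman [10] about $2^{-1.39n}$. Efficient decoders are known for lattices whose distance falls short of Minkowski's by a slowly growing factor [11], [12].

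In this work we give what is, to our knowledge, the first subexponential construction with the Minkowski–Hlawka exponent. Theorem 7 has a free parameter, and its two extreme settings are as follows.

| Packing density | Random bits (polynomial time) | Deterministic construction and decoding time |
|---|---|---|
| $2^{-(1+\epsilon)n}$ | $O(n^{1-c})$, with $c=\Omega(\epsilon/\ln(1/\epsilon))$ | $2^{O(n^{1-c})}$ |
| $2^{-n-O(n(\ln\ln n)^2/\ln n)}$ | $O(n/\ln^5 n)$ | $2^{O(n/\ln^5 n)}$ |

We avoid the union bound by condensing in two steps. The first step has no seed. It is a Reed–Solomon syndrome of nearly optimal length, and its kernel has only $2^{o(n)}$ short vectors, all of which can be listed. The second step is a hash with an $o(n)$-bit seed that removes them.

The analysis of the first step interpolates a polynomial in derivatives that are never transmitted. This idea, including the restriction of monomials by their total derivative order, is due to Brakensiek, Chen, Putterman, Zhang and Zheng [13], who used it to list decode Reed–Solomon codes over prime fields. We need a soft-decision form, in the sense of Koetter and Vardy [14], with an almost linear number of derivatives and no loss in the leading constant. We prove this form from scratch. The resulting differential equation is solved by Kopparty's method [15].

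The result falls short of the ultimate goal in two ways. The deterministic construction does not run in polynomial time, and the method does not reach the GV bound in the binary Hamming metric (see Section V-C).

Section II fixes notation. Section III gives the soft decoder for Reed–Solomon codes, and Section IV builds the condensers from it. Section V constructs the lattices and treats the Gaussian channel and other metrics.

## II. Preliminaries

Throughout, $n$ exceeds a sufficiently large absolute constant, $b$ is an integer parameter, and
$$4\le b\le \frac{\ln n}{10\ln\ln n},\qquad h:=\lceil n^{1-1/(2b)}\rceil .$$
Thus $n^{1/b}\ge\ln^{10}n$ and $n^{7/8}\le h\le 1+n/\ln^5 n$. Implied constants are absolute unless stated otherwise.

### A. Lattices and Additive Noise

The determinant of a full-rank lattice $\Lambda\subseteq\mathbb Z^n$ is its index in $\mathbb Z^n$. Let $\mathcal B(y,\rho)$ be the closed Euclidean ball with center $y$ and radius $\rho$. If $\mathcal B(0,\rho)$ contains no nonzero point of $\Lambda$, then the packing density of $\Lambda$ is at least
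$$2^{-n}\,\mathrm{vol}(\mathcal B(0,\rho))/\det\Lambda. \tag{1}$$

We treat balls as special cases of the sets of likely outcomes of a memoryless noise.

**Definition 1.** Let $c_1,\dots,c_n\colon\mathbb Z\to[0,\infty]$ be *cost functions* and let $y\in\mathbb R^n$ be such that, for all $j$ and $x$,
$$\sum_{x'\in\mathbb Z}e^{-c_j(x')}\le1,\qquad c_j(x)\ge|x-y_j|/b .$$
Then $\mathcal N:=\{z\in\mathbb Z^n:\sum_jc_j(z_j)\le Hn\}$ is called a *$(b,H)$-noise set*.

Such a set has at most $e^{Hn}$ elements. We always take $H$ to be rational. In algorithmic statements, $y$ is rational and the finite costs are rational and computable in polynomial time. We suppress polynomial factors in their bit lengths.

### B. Condensers

Let $F_u\colon\mathbb Z^n\to G$ be homomorphisms to a finite abelian group, indexed by a seed $u$. We say that $F_u$ *isolates* $z\in\mathcal N$ if no other element of $\mathcal N$ has the same image. If each element is isolated by most seeds, then the family is a linear lossless condenser for $\mathcal N$. As in [3], we regard $F_u$ as a parity check. Its kernel is a lattice of determinant at most $|G|$, and it has no nonzero point in $\mathcal N$ whenever $0\in\mathcal N$ is isolated.

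### C. Differential Equations Over Prime Fields

The Hasse derivatives of a polynomial $f$ are defined by $f(X+T)=\sum_jf^{[j]}(X)T^j$. For $Q\in\mathbb F_p[X,Y_0,\dots,Y_{L-1}]$, write
$$Q[f]:=Q(X,f^{[0]},\dots,f^{[L-1]}).$$
The *$Y$-degree* of $Q$ is its total degree in $Y_0,\dots,Y_{L-1}$. The following lemma is essentially from [15]. A proof is given in the Appendix.

**Lemma 2.** *Let $p$ be prime, and let $K,\lambda,L$ be positive integers with $K\le p$, $\lambda\le L$ and $L+2\lambda\le p$. Let $Q\ne0$ have $X$-degree less than $\lambda K$ and $Y$-degree less than $L+\lambda$. Then at most $p^{2L+3}$ polynomials $f\in\mathbb F_p[X]$ of degree less than $K$ satisfy $Q[f]=0$, and they can be listed in time $p^{O(L)}$.*

## III. Soft Decoding of Reed–Solomon Codes

In soft decoding, each position $a$ and symbol $v$ receive a multiplicity $m(a,v)$, and one seeks the polynomials that collect a large total multiplicity. In the next lemma a multiplicity $m$ costs $e^{m/\lambda}$. Multiplicities can therefore be affine functions of log-likelihoods, which is what leads to the exact entropy in Section IV.

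**Lemma 3.** *Let $K,\lambda\ge1$ be integers, $L:=\lceil\lambda\ln(8\lambda)\rceil$, and $A\subseteq\mathbb F_p$. Suppose that $m\colon A\times\mathbb F_p\to\mathbb Z_{\ge0}$ satisfies*
$$\sum_{(a,v):\,m(a,v)>0}e^{m(a,v)/\lambda}<\lambda K/2. \tag{2}$$
*Then there is a nonzero $Q\in\mathbb F_p[X,Y_0,\dots,Y_{L-1}]$, of $X$-degree less than $\lambda K$ and $Y$-degree less than $L+\lambda$, such that $(X-a)^{m(a,f(a))}$ divides $Q[f]$ for all $f\in\mathbb F_p[X]$ and $a\in A$.*

*Proof.* Let $P(w)$ count the integer partitions of size at most $w$, including the empty one, with $P(w)=0$ for $w<0$. The series
$$\sum_wP(w)x^w=(1-x)^{-1}\prod_{j\ge1}(1-x^j)^{-1}$$
converges at $x=e^{-1/\lambda}$. Hence $P(w)e^{-w/\lambda}$ attains its maximum at some $W\ge0$, and
$$P(W+i)\le e^{i/\lambda}P(W)\qquad\text{for every integer }i. \tag{3}$$

We first count unknowns. Exactly $P(W-j)$ partitions of size at most $W$ have a part equal to $j$. By (3), the number that have a part of size at least $L$ is at most
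$$\sum_{j\ge L}P(W-j)\le P(W)\,\frac{e^{-L/\lambda}}{1-e^{-1/\lambda}}\le P(W)\,\frac{2\lambda}{8\lambda}=\frac{P(W)}4 .$$
By conjugation of partitions, the same bound holds for those with at least $L$ parts. So at least $P(W)/2$ partitions $(\mu_1,\dots,\mu_k)$ of size at most $W$ have $k<L$ and all $\mu_i<L$. We seek $Q$ in the span of the monomials
$$X^\alpha\,Y_0^{\beta}\,Y_{\mu_1}\cdots Y_{\mu_k},\qquad 0\le\alpha<\lambda K,\quad 0\le \beta<\lambda,$$
where $\mu$ ranges over these partitions. There are at least $\lambda^2KP(W)/2$ such monomials.

We next count constraints. Fix $(a,v)$ with $m:=m(a,v)>0$. Set $Z_0:=v$, let $Z_1,Z_2,\dots$ be indeterminates, and substitute
$$X=a+T,\qquad Y_j=\sum_{r\ge j}\binom rjZ_rT^{r-j}. \tag{4}$$
We require the coefficients of $T^0,\dots,T^{m-1}$ to vanish as polynomials in $Z_1,Z_2,\dots$. If $f(a)=v$, then setting $Z_r=f^{[r]}(a)$ turns (4) into the expansion of $Q[f]$ at $a$. So this requirement gives the claimed divisibility.

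Give $Z_r$ weight $r$ and $T$ weight $-1$. The series replacing $Y_j$ is homogeneous of weight $j$, and all terms of $(a+T)^\alpha$ have weight at most $0$. Therefore the coefficient of $T^i$ involves only monomials in $Z_1,Z_2,\dots$ of weight at most $W+i$. There are $P(W+i)$ of these. By (3), the pair $(a,v)$ imposes at most
$$\sum_{i<m}P(W+i)\le P(W)\,\frac{e^{m/\lambda}-1}{e^{1/\lambda}-1}\le\lambda P(W)e^{m/\lambda}$$
homogeneous linear constraints on $Q$. By (2), there are fewer than $\lambda^2KP(W)/2$ constraints in all, so a nonzero solution exists. ∎

**Corollary 4.** *In the setting of Lemma 3, suppose that $p$ is prime, $K\le p$ and $L+2\lambda\le p$. Then at most $p^{2L+3}$ polynomials $f$ of degree less than $K$ satisfy*
$$\sum_{a\in A}m(a,f(a))\ge(L+2\lambda)K, \tag{5}$$
*and they can be listed in time $p^{O(L)}$.*

*Proof.* We have $\deg Q[f]<(L+2\lambda)K$, so (5) forces $Q[f]=0$, and Lemma 2 applies.

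To compute $Q$, impose the constraints above on all polynomials within the two degree bounds. There are at most $\lambda K2^{2L+\lambda}$ unknowns. By (2), every multiplicity satisfies $m\le2\lambda\ln p$. Each coefficient of $T^i$ with $i<m$ has degree less than $L+\lambda$ in at most $L+m$ indeterminates, so it has at most $2^{2L+\lambda+m}$ terms. The linear system thus has size $p^{O(L)}$, and any nonzero solution will do. ∎

## IV. Condensers for Memoryless Noise

Corollary 4 loses a constant number of nats per field symbol. To make this negligible, we pack $b$ coordinates into each symbol. Fix $H$ with $0<H\le(\ln n)/(5b)$.

> **Construction 1: The seedless map $S$.**
>
> - *Parameters.* Let $N:=\lceil n/b\rceil$, and let $p$ be the least prime with $p\ge N$. Put
> $$B:=\lfloor p^{1/b}\rfloor,\quad\lambda:=\lfloor p/B\rfloor,\quad\ell:=\lfloor\ln\lambda\rfloor,\quad t:=\Big\lceil\frac{Hn+10N}{\ell}\Big\rceil,\quad K:=N-t.$$
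> - *Packing.* Split $z\in\mathbb Z^n$ into $N$ blocks $z^{(a)}$ of at most $b$ coordinates, indexed by $a\in A:=\{0,\dots,N-1\}\subseteq\mathbb F_p$. Map a block $(x_1,x_2,\dots)$ to the symbol $\varphi(x):=\sum_ix_iB^{i-1}\bmod p$.
> - *Output.* $S(z)\in\mathbb F_p^{\,t}$ is the syndrome of $(\varphi(z^{(a)}))_{a\in A}$ with respect to the Reed–Solomon code of dimension $K$ on $A$.

We record some estimates. Since $N\le p\le2N$, we have $B\ge n^{1/b}/2\ge(\ln^{10}n)/2$. With $L$ as in Lemma 3, this gives $L+2\lambda\le p$. Next,
$$\ell\ge(1-1/b)\ln p-2\ge(1-2/b)\ln p\ge(\ln p)/2 .$$
As $Hn\le N(\ln n)/5$, it follows that $t\le(2/5+o(1))N$, and so $K\ge N/2$. Finally,
$$t\ln p\le(1+4/b)(Hn+10N)+\ln p=Hn+O\big((H+1)n/b\big). \tag{6}$$
The output length is thus close to $Hn$ nats, the entropy bound for a noise set.

**Theorem 5.** *For every $(b,H)$-noise set $\mathcal N$ and every $s\in\mathbb F_p^{\,t}$, at most $2^h$ vectors $z\in\mathcal N$ have $S(z)=s$. They can be listed in time $2^{O(h)}$.*

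*Proof.* We first find the possible symbol sequences, and then the vectors that give each sequence. Note that every $z\in\mathcal N$ satisfies
$$|z_j-y_j|\le bHn\le(n\ln n)/5\qquad\text{for all }j. \tag{7}$$

Fix a word $(g_a)_{a\in A}$ with syndrome $s$. If $S(z)=s$, then $\varphi(z^{(a)})=g_a+f(a)$ for a polynomial $f$ of degree less than $K$. Let $C_a(v)$ be the least total cost of a value $x$ for block $a$ that obeys (7) and has $\varphi(x)=g_a+v$, or $\infty$ if there is none. All these numbers can be found by enumeration in time $n^{O(b)}$. By Definition 1, $\sum_ve^{-C_a(v)}\le1$. Set
$$m(a,v):=\max\{0,\lfloor\lambda(\ell-2-C_a(v))\rfloor\}.$$
The left side of (2) is at most $Ne^{\ell-2}\le N\lambda/e^2<\lambda K/2$, so (2) holds.

If $f$ comes from some $z\in\mathcal N$, then $\sum_aC_a(f(a))\le Hn$. Using $t\ell\ge Hn+10N$ and $L\le\lambda(\ell+5)$, we get
$$\sum_am(a,f(a))\ge\lambda\big(N(\ell-3)-Hn\big)\ge\lambda(K\ell+7N)\ge(L+2\lambda)K.$$
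By Corollary 4, there are at most $p^{2L+3}=\exp(O(n\ln^2n/B))$ possibilities for $f$, and they can be listed in time of the same form.

Now fix $f$. Call a block *far* if one of its coordinates has $|z_j-y_j|\ge B/2$. We claim that a block that is not far is determined by its symbol. Indeed, two such blocks differ by an integer vector $d$ with all $|d_i|\le B-1$. Then $|\sum_id_iB^{i-1}|<B^b\le p$, so $\varphi(d)=0$ implies that $\sum_id_iB^{i-1}=0$ over the integers. The first nonzero $d_i$ would be divisible by $B$, so $d=0$.

A far block costs at least $B/(2b)$, so a vector in $\mathcal N$ has at most $2bHn/B\le(n\ln n)/B$ far blocks. By (7), each has at most $(n\ln n)^b$ possible values. Guessing their positions and values leaves $\exp(O(n\ln^3n/B))$ candidates for $z$, and each can be tested directly.

The total is $\exp(O(n^{1-1/b}\ln^3n))$, which is at most $2^h$ because $n^{1/(2b)}\ge\ln^5n$. ∎

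A standard polynomial hash now separates the few vectors that share a syndrome.

> **Construction 2: The ensemble $\{\Lambda_u\}$.**
>
> - Let $q$ be the least prime above $n^2$, and let $\mathbb F$ be the smallest extension of $\mathbb F_q$ with at least $n4^h$ elements.
> - For each seed $u\in\mathbb F$, define
> $$F_u(z):=\Big(S(z),\ \sum_{j=1}^nz_ju^{j-1}\Big)\in\mathbb F_p^{\,t}\times\mathbb F,\qquad\Lambda_u:=\ker F_u .$$

The ensemble has $|\mathbb F|\le2n^34^h=2^{O(h)}$ members. The field can be built deterministically in polynomial time [16]. Given $u$, a basis of $\Lambda_u$ is then found in polynomial time by integer linear algebra. By (6) and $h=O(n/b)$,
$$\ln\det\Lambda_u\le Hn+O\big((H+1)n/b\big). \tag{8}$$

**Corollary 6.** *Let $\mathcal N$ be a $(b,H)$-noise set and $z\in\mathcal N$. All but a $2^{-h}$ fraction of the maps $F_u$ isolate $z$, and one that does can be found deterministically in time $2^{O(h)}$.*

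*Proof.* By Theorem 5, fewer than $2^h$ other vectors $z'\in\mathcal N$ have $S(z')=S(z)$. By (7), each difference $z-z'$ is nonzero modulo $q$. So $\sum_j(z_j-z_j')u^{j-1}$ vanishes for fewer than $n$ seeds, and at most $n2^h\le2^{-h}|\mathbb F|$ seeds fail. To find a good seed, list the vectors $z'$ and try every $u$. ∎

## V. Explicit Dense Lattices

### A. Sphere Packing

We apply Section IV to Gaussian costs. The variance is taken large enough that the integer grid causes little loss.

**Theorem 7.** *Let $\rho:=b\sqrt n$. There is an ensemble of $2^{O(h)}$ lattices $\Lambda_u\subseteq\mathbb Z^n$, each computable from its index $u$ in polynomial time, with the following properties.*

1. *All but a $2^{-h}$ fraction of them have minimum distance greater than $\rho$ and packing density at least*
$$2^{-n}\exp\big(-O(n\ln b/b)\big).$$
2. *Such a member can be found deterministically in time $2^{O(h)}$.*
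3. *For every $u$, every ball of radius $\rho$ contains at most $2^h$ points of $\Lambda_u$. Given a rational center, they can be listed in time $2^{O(h)}$.*

*Proof.* Choose a rational $\gamma$ that exceeds $\ln(1+b\sqrt{2\pi})$ by at most $1/b$. For $y\in\mathbb R^n$, put
$$c_j(x):=\frac{(x-y_j)^2}{2b^2}+\gamma,\qquad H:=\gamma+\frac12 .$$
The sum of a nonnegative unimodal function over $\mathbb Z$ is at most its maximum plus its integral. Hence $\sum_xe^{-c_j(x)}\le e^{-\gamma}(1+b\sqrt{2\pi})\le1$. Also $c_j(x)\ge|x-y_j|/b$, since $\gamma\ge1/2$. So these costs define a $(b,H)$-noise set, and it is exactly $\mathbb Z^n\cap\mathcal B(y,\rho)$. Moreover $H\le\ln b+2\le(\ln n)/(5b)$, so Construction 2 applies. It does not depend on $y$.

The third claim is Theorem 5 with $s=0$, followed by a membership test. Corollary 6 with $y=z=0$ shows that all but a $2^{-h}$ fraction of the lattices have minimum distance greater than $\rho$, and finds one that does.

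For the density, note that $H=\ln(b\sqrt{2\pi e})+O(1/b)$. By (8) and Stirling's formula,
$$\det\Lambda_u\le(b\sqrt{2\pi e})^n\,e^{O(n\ln b/b)},\qquad\mathrm{vol}(\mathcal B(0,\rho))=\frac{\pi^{n/2}\rho^n}{\Gamma(n/2+1)}=\frac{(b\sqrt{2\pi e})^n}{\Theta(\sqrt n)}. \tag{9}$$
Substituting in (1) completes the proof. ∎

The first row of the table in Section I is the case $b=\Theta(\epsilon^{-1}\ln(1/\epsilon))$. The second row takes the largest permitted $b$.

### B. The Gaussian Channel

Suppose that a lattice point is sent and independent Gaussian noise of variance $\sigma^2$ is added to each coordinate. Poltyrev [17] showed that reliable decoding is possible with the ratio $(\det\Lambda)^{2/n}/(2\pi e\sigma^2)$ arbitrarily close to $1$, and not below $1$. The single lattice found in Theorem 7 approaches this limit. The passage from list decoding to unique decoding by a sharp threshold has a known analogue for codes [18].

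**Corollary 8.** *Let $\Lambda$ be a member of the ensemble in Theorem 7 with minimum distance greater than $\rho$. Let $\eta\ge6\sqrt{h/n}$ and $\sigma:=b/(1+\eta)$, so that*
$$\frac{(\det\Lambda)^{2/n}}{2\pi e\sigma^2}\le(1+\eta)^2e^{O(\ln b/b)}.$$
*The decoder that lists the lattice points within distance $\rho$ and outputs the nearest one errs with probability at most $2e^{-\eta^2n/32}$.*

*Proof.* The bound on the ratio follows from (9). Let $\mathcal V$ be the Voronoi cell of $\Lambda$, and let $\nu$ be the centered Gaussian measure with variance $b^2$ per coordinate. For $x\in\mathcal V$, no point of $x+\Lambda$ is shorter than $x$, and at most $2^h$ of them lie in $\mathcal B(0,\rho)$. Integrating over $\mathcal V$ gives
$$2^h\nu(\mathcal V)\ge\nu(\mathcal B(0,\rho))\ge1/2,$$
and hence $\nu(\mathcal V)\ge e^{-h}$.

The cell is convex and contains $\mathcal B(0,\rho/2)$, so $(1+\eta)\mathcal V\supseteq\mathcal V+\mathcal B(0,\eta\rho/2)$. The Gaussian isoperimetric inequality implies that if $\nu(E)\ge e^{-\alpha^2/2}$ and $\tau\ge\alpha\ge0$, then
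$$\nu\big(E+\mathcal B(0,\tau b)\big)\ge1-e^{-(\tau-\alpha)^2/2}.$$
Take $\alpha=\sqrt{2h}$ and $\tau=\eta\sqrt n/2$, so that $\tau-\alpha\ge\eta\sqrt n/4$. After rescaling, noise of variance $\sigma^2$ leaves $\mathcal V$ with probability at most $e^{-\eta^2n/32}$. By Gaussian concentration, its length exceeds $\rho=(1+\eta)\sigma\sqrt n$ with probability at most $e^{-\eta^2n/2}$. Outside these two events and a null set, the decoder is correct. ∎

### C. Other Metrics

The construction is not specific to the Euclidean norm. Let $w\colon\mathbb Z\to\mathbb Z_{\ge0}$ be computable in polynomial time, with $w(0)=0$ and $w(x)\ge|x|$. Define the weight of $z\in\mathbb Z^n$ to be $\sum_jw(z_j)$, and let $V_n$ count the vectors of weight at most $\delta n$. The GV argument gives a lattice of determinant about $V_n$ with no nonzero vector of weight at most $\delta n$.

**Corollary 9.** *For every such $w$ and all $\delta,\epsilon>0$, there is $c>0$ with the following property. For large $n$, a lattice $\Lambda\subseteq\mathbb Z^n$ with $\det\Lambda\le V_ne^{\epsilon n}$ and no nonzero vector of weight at most $\delta n$ can be constructed deterministically in time $2^{O(n^{1-c})}$. It can also be sampled with high probability in polynomial time from $O(n^{1-c})$ random bits.*

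*Proof.* Constants here may depend on $w$, $\delta$ and $\epsilon$. Let $\theta(\beta):=\sum_xe^{-\beta w(x)}$. Under the distribution $e^{-\beta w(x)}/\theta(\beta)$, the mean of $w$ decreases continuously from $\infty$ to $0$ as $\beta$ ranges over $(0,\infty)$. Choose $\beta$ so that this mean is $\delta$.

By the central limit theorem, a vector with independent coordinates from this distribution has weight in $[\delta n-\sqrt n,\delta n]$ with probability $\Omega(1)$. Each such vector has probability at most $e^{-\beta(\delta n-\sqrt n)}\theta(\beta)^{-n}$. Therefore
$$\ln V_n\ge n(\beta\delta+\ln\theta(\beta))-O(\sqrt n).$$

Choose rationals $\beta'\ge\beta$, $\gamma\ge\ln\theta(\beta)$ and $H\ge\beta'\delta+\gamma$ with $H\le\beta\delta+\ln\theta(\beta)+\epsilon/2$. For any constant $b\ge\max\{4,1/\beta'\}$, the costs $c_j(x):=\beta'w(x)+\gamma$ define a $(b,H)$-noise set that contains every vector of weight at most $\delta n$. Apply Corollary 6 with $z=0$, and take $b$ large enough in (8). ∎

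The binary Hamming metric is not covered. Over the integers, the differences of binary words carry signs. Those of weight at most $\delta n$ number about $2^{(h_2(\delta)+\delta)n}$ for $\delta<1/2$, where $h_2$ is the binary entropy. Intersecting $\{0,1\}^n$ with a suitable coset of our lattices therefore gives rate close to $1-h_2(\delta)-\delta$, rather than $1-h_2(\delta)$. The signs would disappear in characteristic two, but there Lemma 2 has no analogue: every square satisfies $f^{[1]}=0$.

## Appendix: Proof of Lemma 2

Set $Q_0:=Q$. As long as $Q_i$ involves some $Y_j$, let $j_i$ be the largest such index and put $Q_{i+1}:=\partial Q_i/\partial Y_{j_i}$. All degrees in the variables $Y_j$ are less than $p$, so $Q_{i+1}\ne0$. After fewer than $L+\lambda\le p$ steps we reach a nonzero polynomial in $X$ alone.

Thus every solution $f$ has an index $i$ with $Q_i[f]=0$ and $Q_{i+1}[f]\ne0$. Since $\deg Q_{i+1}[f]<(L+2\lambda)K\le p^2$, some $\xi\in\mathbb F_{p^2}$ has $Q_{i+1}[f](\xi)\ne0$.

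Write $j:=j_i$ and $f(\xi+T)=\sum_{r<K}f_rT^r$. For $r\ge1$, the coefficient of $T^r$ in $Q_i[f](\xi+T)$ equals
$$\binom{j+r}{j}\,Q_{i+1}[f](\xi)\,f_{j+r}+\big(\text{a polynomial in }f_0,\dots,f_{j+r-1}\big),$$
where the last polynomial depends only on $Q_i$, $\xi$ and $r$. The value $Q_{i+1}[f](\xi)$ is determined by $f_0,\dots,f_j$. The binomial coefficient is nonzero modulo $p$ whenever $j+r<K\le p$. Since every coefficient of $Q_i[f](\xi+T)$ vanishes, the data $(i,\xi,f_0,\dots,f_j)$ determine all remaining coefficients of $f$ in turn.

There are at most $p\cdot p^2\cdot p^{2L}$ choices of these data. For each, we carry out the recursion and test whether the result lies in $\mathbb F_p[X]$ and solves $Q[f]=0$. As $Q$ has at most $\lambda K2^{2L+\lambda}$ terms, the total time is $p^{O(L)}$. ∎
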